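\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Absolute continuity for integrable Schr\"odinger flows]
{A necessary and sufficient condition for absolute continuity in the
long-time dynamics of integrable Schr\"odinger flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the weak limits of the position densities of solutions to the
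semiclassical Schr\"odinger equation with Hamiltonian $H(\xi)$ on the torus,
averaged on a time scale $\tau_h$. Anantharaman, Fermanian-Kammerer and
Maci\`a proved that these limits are absolutely continuous when the Hessian of
$H$ is definite and $\tau_h\gtrsim1/h$. We give a necessary and sufficient
condition, valid for every Hamiltonian and every time scale. For smooth $H$
and polynomial times, and for analytic $H$ and all times, it reduces to a
condition on polynomials defined on rational subspaces. This determines the
threshold between concentration and absolute continuity for degenerate
Hamiltonians, which those authors left open. The threshold can depend on
Diophantine properties of $H$, even when $H$ is a polynomial.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Integrable Schr\"odinger flows on long time scales}

Let $\T^d=(\R/2\pi\Z)^d$, with normalised Lebesgue measure $dx$, and let
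$H:\R^d\to\R$ be a function. We consider the equation
\[
ih\partial_t\psi_h=H(hD_x)\psi_h,\qquad \psi_h|_{t=0}=u_h\in L^2(\T^d),
\]
as $h\to0^+$. A \emph{time scale} is a family $\tau=(\tau_h)_{h>0}$ of positive
numbers. The solution at time $\tau_ht$ is
\[
U_h(t)u_h=\sum_{n\in\Z^d}\widehat u_h(n)\,e^{i(n\cdot x-t\lambda_h(n))},
\qquad \lambda_h(n):=\frac{\tau_h}{h}H(hn).
\]
Given $h_j\to0^+$, a bounded sequence $(u_j)$ in $L^2(\T^d)$ is called
\emph{$h$-oscillating} if
\[
\lim_{R\to\infty}\limsup_{j\to\infty}\sum_{|h_jn|>R}|\widehat u_j(n)|^2=0.
\]
As in \cite{AFM12}, $\cM(\tau)$ denotes the set of weak-$*$ limits, in
$L^\infty(\R;\mathcal P(\T^d))$, of the probability measures
$|U_{h_j}(t)u_j|^2dx$. Here $(h_j)$ is any sequence tending to $0$, and
$(u_j)$ is any normalised $h$-oscillating sequence. Our purpose is to find all
the pairs $(H,\tau)$ for which
\begin{equation}\tag{AC}
\text{every element of $\cM(\tau)$ is absolutely continuous with respect to
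$dt\,dx$.}
\end{equation}

The main theorem of Anantharaman, Fermanian-Kammerer and Maci\`a \cite{AFM12}
concerns smooth Hamiltonians. It produces singular limits, carried by resonant
orbits, when $\tau_h\ll1/h$. It proves (AC) when $\tau_h\gtrsim1/h$ and $d^2H$
is everywhere definite. In \cite[\S4.2]{AFM12} it is shown that a degenerate
critical point allows concentration for longer times. Whether a threshold
exists in that situation, and what it is, is left open there.

\subsection{Semiclassical measures}

Our results are local in frequency, so we lift the limits to phase space. Let
$\Op_h$ be the Weyl quantization. If $(u_j)$ is bounded in $L^2(\T^d)$ then,
along a subsequence,
\begin{equation}\label{e:mu}
\int_\R\big\langle\Op_{h_j}(a(t,\cdot))U_{h_j}(t)u_j,U_{h_j}(t)u_j\big\rangle\,dt
\longrightarrow\int a\,d\mu,\qquad a\in C_c^\infty(\R\times\T^d\times\R^d),
\end{equation}
for a positive measure $\mu=\mu(t,dx,d\xi)\,dt$. Its image under
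$(t,x,\xi)\mapsto(t,\xi)$ has the form $dt\otimes\bar\mu$. The measures
obtained from normalised sequences form the set $\tM(\tau)$. The elements of
$\cM(\tau)$ are the projections on $(t,x)$ of those obtained from
$h$-oscillating sequences. The properties of $\mu$ that we use are collected
in the appendix.

\subsection{Regularity of semiclassical measures}

We write $\N=\{1,2,\dots\}$, $[r]=\{1,\dots,r\}$ and
$\Delta_kf(n)=f(n+k)-f(n)$. For a sequence $(k_i)_{i\in\N}$ and a finite set
$I\subset\N$ we put $k_I=\sum_{i\in I}k_i$, with $k_\emptyset=0$.

\begin{definition}\label{d:cube}
A \emph{resonant cube} based at $\xi_0\in\R^d$ consists of vectors
$k_i\in\Z^d\setminus\{0\}$ and numbers $\omega_i\in\R$ ($i\in\N$), together
with sequences $h_j\to0^+$ and $n_j\in\Z^d$, such that $h_jn_j\to\xi_0$ and
\begin{equation}\label{e:cube}
\limsup_{j\to\infty}\big|\Delta_{k_i}\lambda_{h_j}(n_j+k_I)-\omega_i\big|\le2^{-i}
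\end{equation}
for every $i\in\N$ and every finite $I\subset\N\setminus\{i\}$. We denote by
$Z(\tau)$ the set of points at which some resonant cube is based.
\end{definition}

Thus $\lambda_{h_j}$ increases by nearly the same amount along parallel edges
of the cube with vertices $n_j+k_I$. Such cubes are the only obstruction to
absolute continuity.

\begin{theorem}\label{t:main}
Let $H:\R^d\to\R$ be any function and $\tau$ any time scale.

(1) If $\xi_0\in Z(\tau)$, there is $\nu\in\cM(\tau)$ such that
$\nu\otimes\delta_{\xi_0}\in\tM(\tau)$ and $\nu(t,\cdot)$ is singular with
respect to $dx$ for almost every $t$.

(2) Let $\mu\in\tM(\tau)$ and let $K\subset\R^d$ be a Borel set disjoint from
$Z(\tau)$. Then the restriction of $\mu$ to $\R\times\T^d\times K$ is
absolutely continuous with respect to $dt\otimes dx\otimes\bar\mu$.

In particular, {\rm(AC)} holds if and only if $Z(\tau)=\emptyset$.
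\end{theorem}

\begin{remark}
Take $H(\xi)=|\xi|^2$ and $\tau_h=1/h$. Comparing \eqref{e:cube} for
$I=\emptyset$ and $I=\{l\}$ gives $|k_i\cdot k_l|\le2^{-i}$ for $l\ne i$. The
integer vectors $k_i$ would be pairwise orthogonal, so there is no resonant
cube. This recovers the theorem of Bourgain \cite{Bou97}, of which
\cite{AM14} gives a microlocal proof.
\end{remark}

The closest earlier work is \cite{AFM15}, the expanded version of
\cite{AFM12}. In its Section~4.5, definiteness is replaced by a weaker
sufficient condition on the Hessian, which covers isoenergetically
non-degenerate Hamiltonians when $d=2$. The threshold remains $1/h$. For
quadratic forms with a rational isotropic vector, examples of concentration
appear in \cite{AFM12,AFM15} and, for quantum maps, in \cite{FD26}.

In another direction, recent lossless Strichartz estimates \cite{DFGGL,Yang}
give higher integrability of the densities for the Laplacian. See also
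\cite{Dec26} for positively curved hypersurfaces, and \cite{BZ25} for the link
with observability. We do not use these results. In the generality of
Theorem~\ref{t:main}, $L^1$ cannot be replaced by any $L^p$ with $p>1$, even
for non-degenerate quadratic forms (Section~\ref{s:limits}). On the other
hand, (AC) is stable under bounded perturbations of size $h/\tau_h$, by an
argument of Burq \cite{Burq13} (Proposition~\ref{p:pert}).

The proof of Theorem~\ref{t:main}(2) uses no second microlocalization. It
builds on Bourgain's idea of separating a spectrum into distant clusters
\cite{Bou97,Jak97}. There, curvature places the clusters in subspaces of lower
dimension. We instead iterate a differencing step indefinitely, and this
produces the cube. Part~(1) is a Riesz product construction. Finite cubes are
a classical obstruction in the theory of $\Lambda(p)$ sets
\cite{Mik75,FP83,Hare88}.

\subsection{Polynomial structure of the obstruction}

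In the rest of the introduction $H$ is smooth. A linear subspace of $\R^d$ is
\emph{rational} if it is spanned by integer vectors. For
$v\in\Z^d\setminus\{0\}$, define the order of contact
\[
m(\xi,v):=\inf\{l\ge1:\partial_v^lH(\xi)\ne0\}\in\N\cup\{\infty\}.
\]
We call $(H,\tau)$ \emph{tame at $\xi_0$} if at least one of the following
holds:
\begin{enumerate}
\item[(a)] $\tau_h=O(h^{-N})$ for some $N$;
\item[(b)] $H$ is real analytic near $\xi_0$;
\item[(c)] $m(\xi_0,v)<\infty$ for every $v\in\Z^d\setminus\{0\}$.
\end{enumerate}

\begin{definition}
A \emph{profile} at $\xi_0$ is a polynomial $p$ on a rational subspace
$W\ne\{0\}$ with the following property. There are $h_j\to0^+$ and
$\xi_j\in h_j\Z^d$, with $\xi_j\to\xi_0$, such that
\begin{equation}\label{e:P}
P_j(y):=\frac{\tau_{h_j}}{h_j}\big(H(\xi_j+h_jy)-H(\xi_j)\big)
\end{equation}
converges to $p$ locally uniformly on $W$. The profile is \emph{degenerate} if
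$\partial_wp$ is constant for some $w\in W\setminus\{0\}$. The direction of
$w$ may be irrational.
\end{definition}

\begin{theorem}\label{t:profile}
Suppose that $(H,\tau)$ is tame at $\xi_0$. Then $\xi_0\in Z(\tau)$ if and only
if there is a degenerate profile at $\xi_0$.
\end{theorem}

At the scale $1/h$ this identifies the exact hypothesis that should replace
definiteness.

\begin{corollary}\label{c:morse}
A point $\xi$ belongs to $Z(1/h)$ if and only if there is a rational subspace
$W\ne\{0\}$ on which $dH(\xi)$ vanishes and the quadratic form $d^2H(\xi)$ is
degenerate. Hence {\rm(AC)} holds for $\tau_h=1/h$ if and only if the
restriction of $H$ to every affine subspace with rational direction is a Morse
function.
\end{corollary}

The sufficiency in this corollary is close to \cite[\S4.5]{AFM15}, and we do
not claim it as new.

\subsection{The threshold time scale}

For $v\in\Z^d\setminus\{0\}$ and $R>0$, set
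\begin{equation}\label{e:T}
T_h(v,R):=h\Big(\min_{\xi\in h\Z^d,\ |\xi|\le R}\ \max_{0\le s\le1}
|H(\xi+shv)-H(\xi)|\Big)^{-1}\in(0,\infty].
\end{equation}
The next result shows that the threshold is determined by lattice segments
alone. Subspaces of higher dimension matter only at the threshold itself,
where Theorem~\ref{t:profile} decides.

\begin{theorem}\label{t:threshold}
Suppose that $(H,\tau)$ is tame at every point.

(1) If $\liminf_{h\to0}\tau_h/T_h(v,R)=0$ for some $v$ and $R$, then
$\cM(\tau)$ contains the time-independent Haar measure of the subgroup
$\{x:v\cdot x\in2\pi\Z\}$.

(2) If $\tau_h\gg T_h(v,R)$ for each $v$ and $R$, then {\rm(AC)} holds.

In particular, every smooth $H$ has a critical exponent
\[
\kappa_H:=\sup_{v,R}\ \limsup_{h\to0}\frac{\log T_h(v,R)}{\log(1/h)}\in[0,\infty]:
\]
for $\tau_h=h^{-\kappa}$, {\rm(AC)} fails if $\kappa<\kappa_H$ and holds if
$\kappa>\kappa_H$.
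\end{theorem}

\begin{corollary}\label{c:type}
(1) If $m(\xi,v)\le m$ for all $\xi$ and $v$, then {\rm(AC)} holds for
$\tau_h\gg h^{1-m}$. If moreover $m(\xi_0,v)=m$ for some $v$ and some real
multiple $\xi_0$ of an integer vector, then {\rm(AC)} fails for
$\tau_h\ll h^{1-m}$.

(2) If $m(\xi,v)<\infty$ for all $\xi$ and $v$, then all weak limits of
$|u_h|^2dx$, for normalised $h$-oscillating eigenfunctions of $H(hD_x)$, are
absolutely continuous. This applies to every analytic $H$ that is not constant
on any line with rational direction.
\end{corollary}

The first hypothesis in (1) holds with $m=d+1$ for almost every polynomial
perturbation of any smooth $H$ (Remark~\ref{r:generic}). For a degenerate
critical point whose leading term has no rational zero, the answer is as
follows.

\begin{corollary}\label{c:critical}
Suppose that $H(\xi_0+\eta)=H(\xi_0)+H_m(\eta)+O(|\eta|^{m+1})$, where $H_m$ is
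a homogeneous polynomial of degree $m\ge2$ with no zero in
$\Z^d\setminus\{0\}$. Then $\xi_0\in Z(\tau)$ if $\tau_h\ll h^{1-m}$, and
$\xi_0\notin Z(\tau)$ if $\tau_h\gg h^{1-m}$. For $\tau_h=h^{1-m}$, we have
$\xi_0\in Z(\tau)$ if and only if $\partial_wH_m$ vanishes on $W$ for some
rational subspace $W$ and some $w\in W\setminus\{0\}$.
\end{corollary}

\begin{remark}
Both behaviours occur at the threshold. The Hamiltonians
$\xi_1^2-2\xi_2^2$ and $(\xi_1+\sqrt2\,\xi_2)^2$ satisfy (AC) for
$\tau_h\gg1/h$, by Corollary~\ref{c:type}. By Corollary~\ref{c:morse}, only the
first satisfies it for $\tau_h=1/h$.
\end{remark}

In general, orders of contact do not determine the threshold, and the lattice
in \eqref{e:T} is essential.

\begin{proposition}\label{p:dioph}
Let $m\ge5$ be odd, let $a$ be an irrational number with irrationality exponent
$\iota(a)\in[2,\infty]$, and let
\[
H(\xi)=\xi_1^m+\xi_1\big((\xi_2-1)^2+(\xi_3-a)^2\big)+(\xi_2^2+\xi_3^2)^2 .
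\]
Then $\kappa_H=\min\{m-1,2\iota(a)\}$.
\end{proposition}

Since $\iota$ takes every value in $[2,\infty]$, every real number
$\kappa\ge4$ is the critical exponent of a polynomial in three variables.

\subsection{Organisation of the paper}

Section~\ref{s:freq} contains the differencing step. It is iterated in
Section~\ref{s:iter} to prove Theorem~\ref{t:main}(2), and
Section~\ref{s:sing} proves Theorem~\ref{t:main}(1). These three sections use
no property of $H$. Theorem~\ref{t:profile} and Corollaries~\ref{c:morse}
and~\ref{c:critical} are proved in Section~\ref{s:poly}.
Section~\ref{s:thr} deals with thresholds and with the limits of our
statements.

\section{Frequency analysis of the singular part}\label{s:freq}

\subsection{Concentrating sets of frequencies}

In this section and the next, $\mu$ is obtained through a normalised sequence
$(u_j)$ with parameters $(h_j)$. We write $\lambda_j=\lambda_{h_j}$ and
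$\sigma=dt\otimes dx\otimes\bar\mu$. We assume that there is a \emph{compact}
set $E\subset\R\times\T^d\times\R^d$ with
\begin{equation}\label{e:E}
\sigma(E)=0,\qquad\mu(E)>0,
\end{equation}
and we denote by $K_E$ its projection on the variable $\xi$.

To avoid repeated extractions, fix a free ultrafilter on $\N$. A \emph{family}
is a sequence $A=(A_j)$ of subsets of $\Z^d$. Inclusions, translations and set
operations on families are understood for each $j$. Let $\mu_A$ be the measure
defined by \eqref{e:mu} for the data $\mathbf 1_{A_j}(D_x)u_j$, the limit being
taken along the ultrafilter. Thus $\mu_A=\mu$ for the constant family $\Z^d$.

By Lemma~\ref{l:basic}, $\bar\mu_A\le\bar\mu$, and for a finite partition
$A=A^{(1)}\sqcup\dots\sqcup A^{(L)}$ we have
\begin{equation}\label{e:sub}
\mu_A\le L\sum_{l=1}^L\mu_{A^{(l)}}.
\end{equation}
We say that $A$ is \emph{concentrating} if $\mu_A(E)>0$.

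\begin{lemma}\label{l:pigeon}
Let $A$ be concentrating.

(1) In every finite partition of $A$, one of the parts is concentrating.

(2) For every $\varepsilon>0$ there are infinitely many $j$ for which some
$n\in A_j$ satisfies $\dist(h_jn,K_E)<\varepsilon$.
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{e:sub}. If (2) failed, $\bar\mu_A$ would vanish on
a neighbourhood of $K_E$, and so $\mu_A(E)=0$.
\end{proof}

\subsection{The differencing step}

\begin{proposition}\label{p:diff}
If $A$ is concentrating, there are $k\in\Z^d\setminus\{0\}$, $R>0$ and a
concentrating family $A'\subset A$ such that $A'+k\subset A$ and
$|\Delta_k\lambda_j(n)|\le R$ for all $j$ and all $n\in A_j'$.
\end{proposition}

\begin{proof}
For $R\in\N$, let $B_j^R$ be the set of $n\in A_j$ for which there is no
$k\in\Z^d$ with
\begin{equation}\label{e:neigh}
0<|k|\le R,\qquad n+k\in A_j,\qquad|\Delta_k\lambda_j(n)|\le R.
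\end{equation}
Partition $A\setminus B^R$ according to the first $k$, in a fixed ordering,
that satisfies \eqref{e:neigh}. There are finitely many parts. If one of them
is concentrating for some $R$, we take it as $A'$.

Suppose that this never happens. Then $\mu_{A\setminus B^R}(E)=0$ by
\eqref{e:sub}. Applying \eqref{e:sub} again, now to a partition into two
parts, we get
\begin{equation}\label{e:half}
\mu_{B^R}(E)\ge\tfrac12\mu_A(E)\qquad\text{for every }R.
\end{equation}
The measures $\mu_{B^R}$ have $(t,\xi)$-marginals bounded by
$dt\otimes\bar\mu$. Along a sequence $R\to\infty$ they therefore converge
vaguely to a measure $\mu_\infty$, whose marginal obeys the same bound.

Fix $k\ne0$, $\theta\in C_c^\infty(\R)$ and $b\in C_c^\infty(\R^d)$. If
$R\ge|k|$ and both $n$ and $n+k$ lie in $B_j^R$, then
$|\Delta_k\lambda_j(n)|>R$. Formula \eqref{e:fourier} and the Cauchy--Schwarz
inequality give
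\[
\Big|\int\theta(t)e^{-ik\cdot x}b(\xi)\,d\mu_{B^R}\Big|
\le\|b\|_\infty\sup_{|s|>R}|\widehat\theta(s)|\xrightarrow[R\to\infty]{}0.
\]
So $\mu_\infty$ has no non-zero Fourier mode in $x$. It is the product of $dx$
and its marginal, and hence $\mu_\infty\le\sigma$. Since $E$ is compact,
\eqref{e:half} passes to the limit and gives
\[
0<\tfrac12\mu_A(E)\le\mu_\infty(E)\le\sigma(E)=0,
\]
a contradiction.
\end{proof}

\section{An iterative construction of resonant cubes}\label{s:iter}

\subsection{The outcome of step $r$}

We construct vectors $k_r\in\Z^d\setminus\{0\}$, numbers $\omega_r$ and
concentrating families $A^r$ with the following properties.
\begin{enumerate}
\item[(i)$_r$] For all $j$, all $n\in A_j^r$, all $i\in[r]$ and all
$I\subset[r]\setminus\{i\}$,
\[
|\Delta_{k_i}\lambda_j(n+k_I)-\omega_i|\le2^{-i}.
\]
\item[(ii)$_r$] For each $I\subset[r]$, the numbers $\Delta_{k_I}\lambda_j(n)$,
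with $j\in\N$ and $n\in A_j^r$, lie in a single interval of length $2^{-r-2}$.
\end{enumerate}
For $r=0$ we take $A_j^0=\Z^d$, which is concentrating by \eqref{e:E}.

\subsection{From step $r-1$ to step $r$}

Apply Proposition~\ref{p:diff} to $A^{r-1}$. It gives a vector $k_r$ and a
concentrating family $A'$ such that $A'$ and $A'+k_r$ are contained in
$A^{r-1}$, and $\Delta_{k_r}\lambda_j$ is uniformly bounded on $A_j'$. Divide
the range of these values into finitely many intervals of length $2^{-r}$. By
Lemma~\ref{l:pigeon}(1), after shrinking $A'$ there is $\omega_r\in\R$ with
\begin{equation}\label{e:omega}
|\Delta_{k_r}\lambda_j(n)-\omega_r|\le2^{-r-1},\qquad n\in A_j'.
\end{equation}

We check (i)$_r$ for $n\in A'_j$. If $i<r$, apply (i)$_{r-1}$ at $n$ when
$r\notin I$, and at $n+k_r$ when $r\in I$. If $i=r$, then $I\subset[r-1]$ and
\[
\Delta_{k_r}\lambda_j(n+k_I)-\Delta_{k_r}\lambda_j(n)
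=\Delta_{k_I}\lambda_j(n+k_r)-\Delta_{k_I}\lambda_j(n).
\]
By (ii)$_{r-1}$, the right-hand side has modulus at most $2^{-r-1}$. Together
with \eqref{e:omega}, this gives (i)$_r$.

Summing (i)$_r$ along edges shows that the $2^r$ functions
$\Delta_{k_I}\lambda_j$, $I\subset[r]$, are uniformly bounded on $A_j'$. One
more finite partition yields a concentrating family $A^r\subset A'$ satisfying
(ii)$_r$.

\subsection{Proof of Theorem~\ref{t:main}(2)}

If the conclusion fails, inner regularity provides a compact set
$E\subset\R\times\T^d\times K$ satisfying \eqref{e:E}. Carry out the
construction above. By Lemma~\ref{l:pigeon}(2), there are $j_1<j_2<\cdots$ and
$n_r\in A^r_{j_r}$ with $\dist(h_{j_r}n_r,K_E)<1/r$. Along a subsequence,
$h_{j_r}n_r$ converges to a point $\xi_0\in K_E\subset K$.

For fixed $i$ and $I$, the inequality in (i)$_r$ applies to $n_r$ for all large
$r$. This is \eqref{e:cube}. Hence $\xi_0\in Z(\tau)$, contrary to the
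hypothesis on $K$.\qed

\section{Singular concentration along a resonant cube}\label{s:sing}

We now prove Theorem~\ref{t:main}(1). Fix a resonant cube based at $\xi_0$.

\subsection{The initial data}

Let $J_1,J_2,\dots$ be disjoint finite sets with
$J_l\subset\{l+1,l+2,\dots\}$ and $k_{J_l}\ne0$. The vectors $k_{J_l}$ and the
numbers $\omega_{J_l}$ again form a resonant cube. Indeed, a new edge is a path
of old edges, and $\sum_{i>l}2^{-i}=2^{-l}$.

Every tail of $(k_i)$ has finite sums of arbitrarily large norm, because it is
either unbounded or repeats a non-zero vector infinitely often. We may thus
assume that $|k_i|>2\sum_{l<i}|k_l|$ for all $i$. Then, for finite sums,
\begin{equation}\label{e:dissoc}
\sum_lc_lk_l=0,\quad c_l\in\{0,\pm1,\pm2\}\qquad\Longrightarrow\qquad
c_l=0\ \text{ for all }l.
\end{equation}
Passing to a subsequence of $(h_j,n_j)$, we may also assume that
$h_j\sum_{i\le j}|k_i|\to0$ and that
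\begin{equation}\label{e:edges}
|\Delta_{k_i}\lambda_{h_j}(n_j+k_I)-\omega_i|\le2^{1-i},
\qquad i\in[j],\quad I\subset[j]\setminus\{i\}.
\end{equation}
Define
\[
u_j(x)=2^{-j/2}\sum_{I\subset[j]}e^{i(n_j+k_I)\cdot x}.
\]
These functions are normalised, by \eqref{e:dissoc}. Their rescaled frequencies
$h_j(n_j+k_I)$ tend to $\xi_0$ uniformly in $I$. So they are $h$-oscillating,
and a subsequence has a semiclassical measure $\nu\otimes\delta_{\xi_0}$ with
$\nu\in\cM(\tau)$.

\subsection{Singularity of the limit}

We use the second moment method that is standard for Riesz products; see for
instance \cite{Pey75}. Write $\nu_j(t,dx)=|U_{h_j}(t)u_j|^2dx$. Then
\[
\int e^{-ik\cdot x}\nu_j(t,dx)
=2^{-j}\sum_{\substack{I,J\subset[j]\\k_J-k_I=k}}
e^{-it(\lambda_{h_j}(n_j+k_J)-\lambda_{h_j}(n_j+k_I))}.
\]
Let $l\ne l'$ belong to $[j]$. By \eqref{e:dissoc}, the pairs contributing to
$k=k_l$ are the $2^{j-1}$ pairs with $J=I\sqcup\{l\}$. Those contributing to
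$k=k_l-k_{l'}$ are the $2^{j-2}$ pairs $J=I'\sqcup\{l\}$, $I=I'\sqcup\{l'\}$.
With $X_l(t,x)=e^{-i(k_l\cdot x-\omega_lt)}$, we deduce from \eqref{e:edges}
that
\[
\int X_l\,\nu_j(t,dx)=\tfrac12+O(|t|2^{-l}),\qquad
\int X_l\overline{X_{l'}}\,\nu_j(t,dx)=\tfrac14+O\big(|t|(2^{-l}+2^{-l'})\big),
\]
with absolute constants. Put $F_N=N^{-1}\sum_{l\le N}X_l$. Expanding the
squares gives, for $j\ge N$,
\[
\int|F_N-\tfrac12|^2\,\nu_j(t,dx)\le\frac{C(1+|t|)}N,\qquad
\int|F_N|^2dx=\frac1N.
\]
Integrate the first inequality over a bounded time interval and let
$j\to\infty$. The resulting bounds are summable over the squares $N=q^2$.
Hence, for almost every $t$, $F_{q^2}(t,\cdot)\to1/2$ almost everywhere for
$\nu(t,\cdot)$. By the second identity, $F_{q^2}(t,\cdot)\to0$ almost
everywhere for $dx$. The two measures are therefore mutually singular.

This proves (1). The last assertion of Theorem~\ref{t:main} follows from (1),
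and from (2) with $K=\R^d$.\qed

\section{From resonant cubes to polynomials}\label{s:poly}

\subsection{Three lemmas}

We fix a norm $\|\cdot\|$ on each finite-dimensional space of polynomials.
Tameness is used only through the first lemma. Its analytic case is the Bautin
ideal argument; compare \cite{FY97}.

\begin{lemma}\label{l:taylor}
Let $(H,\tau)$ be tame at $\xi_0$, and let $W\ne\{0\}$ be rational. There is
$N$ with the following property. Let $h_j\to0^+$ and $\xi_j\to\xi_0$, define
$P_j$ by \eqref{e:P}, and let $Q_j$ be the Taylor polynomial of degree $N$ of
$P_j|_W$ at $0$. Then
\[
P_j-Q_j=o(1+\|Q_j\|)\qquad\text{locally uniformly on }W.
\]
\end{lemma}

\begin{proof}
For any $N$, Taylor's formula gives $P_j-Q_j=O(\tau_{h_j}h_j^N)$ on bounded
sets. This settles case (a). In case (c), choose $v\in W\cap\Z^d\setminus\{0\}$
and $N=m(\xi_0,v)$. Then $\|Q_j\|\ge c\,\tau_{h_j}h_j^{N-1}$ for large $j$, and
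the remainder is $O(h_j\|Q_j\|)$.

In case (b), choose coordinates $y$ on $W$ and write
\[
F(\xi,y):=H(\xi+y)-H(\xi)=\sum_{|\alpha|\ge1}c_\alpha(\xi)y^\alpha .
\]
The ring of analytic germs at $\xi_0$ is Noetherian. So there is $N$ such that
every $c_\alpha$ belongs to the ideal generated by the $c_\beta$ with
$|\beta|\le N$. Let $\mathcal I$ be the ideal they generate in the Noetherian
local ring of analytic germs at $(\xi_0,0)\in\R^d\times W$, and let
$\mathfrak m$ be the maximal ideal of this ring. We have
$F\in\mathcal I+\mathfrak m^l$ for every $l$. By Krull's intersection theorem
$F\in\mathcal I$, that is,
\[
F(\xi,y)=\sum_{1\le|\beta|\le N}c_\beta(\xi)G_\beta(\xi,y)
\]
with $G_\beta$ analytic near $(\xi_0,0)$. Expanding each $G_\beta$ in $y$, we
see that $F$ differs from its Taylor polynomial of degree $N$ in $y$ by
$O(|y|^{N+1}\max_{|\beta|\le N}|c_\beta(\xi)|)$. The coefficients of $Q_j$ are
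$\tau_{h_j}h_j^{|\beta|-1}c_\beta(\xi_j)$. Therefore, on bounded sets,
\[
|P_j-Q_j|\le C\tau_{h_j}h_j^N\max_{|\beta|\le N}|c_\beta(\xi_j)|
\le C'h_j\|Q_j\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:norm}
Suppose that every tail of the sequence $(k_i)$ spans $W$. For every $N$ there
is $r$ such that $q\mapsto\max_{I\subset[r]}|q(k_I)|$ is a norm on the
polynomials of degree at most $N$ on $W$.
\end{lemma}

\begin{proof}
The kernels of these seminorms decrease with $r$, so they stabilise. It is thus
enough to show that a polynomial $q$ vanishing at every $k_I$ is zero. Suppose
that $q\ne0$. Since $q(0)=0$, its degree $l$ is positive. For distinct indices
$i_1,\dots,i_l$,
\[
d^lq\,[k_{i_1},\dots,k_{i_l}]=\Delta_{k_{i_1}}\cdots\Delta_{k_{i_l}}q(0)=0 .
\]
There are $l$ disjoint finite sets of indices whose vectors each span $W$. By
multilinearity $d^lq=0$, a contradiction.
\end{proof}

The third lemma is an elementary instance of the fact that orbits of unipotent
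groups are closed.

\begin{lemma}\label{l:period}
Let $p$ be a polynomial on $W$. Suppose that there are $k_i\in W$ with
$|k_i|\ge1$, and $\omega_i\in\R$, such that
$\|p(\cdot+k_i)-p-\omega_i\|\to0$. Then $\partial_wp$ is constant for some
$w\in W\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the span of the partial derivatives of $p$ of all positive
orders. For $f\in\mathcal E$ we have $f(\cdot+k_i)\to f$. Put
\[
\mathcal E_l=\{f\in\mathcal E:\deg f\le l\},\qquad
W_l=\{w\in W:\partial_wf=0\text{ for all }f\in\mathcal E_l\}.
\]
We show by induction on $l$ that $\dist(k_i,W_l)\to0$. This is trivial for
$W_0=W$.

Suppose that $k_i-z_i\to0$ with $z_i\in W_{l-1}$, and let $f\in\mathcal E_l$.
Translating the convergent sequence $f(\cdot+k_i)$ by $z_i-k_i$, we get
$f(\cdot+z_i)\to f$. Since $\partial_{z_i}f\in\mathcal E_{l-1}$, we have
$\partial_{z_i}^2f=0$. Hence
\[
\partial_{z_i}f=f(\cdot+z_i)-f\longrightarrow0 .
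\]
The linear map $w\mapsto\partial_w|_{\mathcal E_l}$ has kernel $W_l$, so
$\dist(z_i,W_l)\to0$. This completes the induction.

Take $l$ so large that $\mathcal E_l=\mathcal E$. As $|k_i|\ge1$, there is a
non-zero $w\in W_l$. All first derivatives of $\partial_wp$ then vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{t:profile}}

Consider a resonant cube based at $\xi_0$. The spans of the tails of $(k_i)$
decrease. After discarding finitely many vectors, we may assume that they are
all equal to one rational subspace $W\ne\{0\}$. Put $\xi_j=h_jn_j$, so that
$P_j(k)=\Delta_k\lambda_{h_j}(n_j)$ for $k\in\Z^d$. Take $N$ from
Lemma~\ref{l:taylor} and $r$ from Lemma~\ref{l:norm}.

By \eqref{e:cube}, $P_j(k_I)$ is bounded in $j$ for each $I$. Therefore
\[
\|Q_j\|\le C\max_{I\subset[r]}|Q_j(k_I)|\le C'+o(1+\|Q_j\|),
\]
and $(Q_j)$ is bounded. A subsequence converges to a polynomial $p$, and then
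$P_j\to p$ locally uniformly on $W$. So $p$ is a profile. Letting $j\to\infty$
in \eqref{e:cube} gives
\[
\max_{I\subset[r]}|p(k_I+k_i)-p(k_I)-\omega_i|\le2^{-i},\qquad i>r.
\]
By Lemmas~\ref{l:norm} and~\ref{l:period}, $p$ is degenerate.

Conversely, let $p$ be a profile on $W$ with $\partial_wp=c$ and $w\ne0$. Let
$L$ be a Lipschitz constant for $p$ on the unit ball of $W$. Dirichlet's
approximation theorem, applied in the lattice $W\cap\Z^d$, gives non-zero
$k_i\in W\cap\Z^d$ and $s_i\in\R$ such that $e_i:=k_i-s_iw$ satisfies
$|e_i|\le2^{-i}/(1+L)$. Then $p(k_I)=cs_I+p(e_I)$ and $|e_I|\le1$. With
$\omega_i=cs_i$, we obtain for $i\notin I$
\[
|p(k_I+k_i)-p(k_I)-\omega_i|=|p(e_I+e_i)-p(e_I)|\le2^{-i}.
\]
Since $P_j\to p$, this is \eqref{e:cube} with $n_j=\xi_j/h_j$.\qed

\subsection{Two explicit cases}

\begin{proof}[Proof of Corollary~\ref{c:morse}]
For $\tau_h=1/h$,
\[
P_j(y)=h_j^{-1}dH(\xi_j)\cdot y+\tfrac12d^2H(\xi_0)[y,y]+o(1).
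\]
If $P_j$ converges on $W$, then $dH(\xi_0)$ vanishes on $W$. Conversely,
suppose that it vanishes on $W$, and choose $\xi_j\in h_j\Z^d$ with
$\xi_j-\xi_0=O(h_j)$. The linear term is then bounded on $W$, so a subsequence
yields a profile. Every profile on $W$ is the sum of
$\frac12d^2H(\xi_0)|_W$ and a linear form. It is degenerate exactly when this
quadratic form is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:critical}]
Condition (c) holds at $\xi_0$. For any $\xi_j\to\xi_0$,
\begin{equation}\label{e:Hm}
P_j=\tau_{h_j}h_j^{m-1}\big(q_j+H_m+o(1)\big),\qquad\deg q_j<m,
\end{equation}
locally uniformly. If $\tau_h\gg h^{1-m}$, a profile on $W$ would make
$H_m|_W$ a limit of polynomials of degree less than $m$. This is impossible
since $H_m|_W\ne0$. If $\tau_h=h^{1-m}$, every profile $p$ on $W$ has leading
part $H_m|_W$. If $\partial_wp$ is constant, then $\partial_wH_m=0$ on $W$,
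because $m\ge2$.

For the converse statements, Dirichlet's theorem provides $h_j\to0$ with
$\dist(\xi_0/h_j,\Z^d)\to0$. We can then choose $\xi_j\in h_j\Z^d$ with
$\xi_j-\xi_0=o(h_j)$, and \eqref{e:Hm} holds with $q_j=0$. On every non-zero
rational $W$, this gives the profile $H_m|_W$ if $\tau_h=h^{1-m}$, and the
degenerate profile $0$ if $\tau_h\ll h^{1-m}$.
\end{proof}

\section{Thresholds between time scales}\label{s:thr}

\subsection{Proof of Theorem~\ref{t:threshold}}

(1) By hypothesis there are $h_j\to0$ and $\xi_j\in h_j\Z^d$, with
$|\xi_j|\le R$, such that $\max_{0\le s\le1}|P_j(sv)|\to0$. We may assume that
$(\xi_j)$ converges. Lemma~\ref{l:taylor} with $W=\R v$ gives
$\|Q_j\|=o(1+\|Q_j\|)$. Hence $Q_j\to0$, and $P_j\to0$ locally uniformly on
$\R v$.

Choose integers $L_j\to\infty$ so slowly that $h_jL_j\to0$ and
$\max_{0\le l<L_j}|P_j(lv)|\to0$. With $n_j=\xi_j/h_j$, set
\[
u_j(x)=L_j^{-1/2}\sum_{0\le l<L_j}e^{i(n_j+lv)\cdot x}.
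\]
This sequence is normalised and $h$-oscillating. Moreover
$U_{h_j}(t)u_j-e^{-it\lambda_{h_j}(n_j)}u_j\to0$ in $L^2$, locally uniformly in
$t$. Finally $|u_j|^2$ is the Fej\'er kernel evaluated at $v\cdot x$, which
converges to the stated Haar measure.

(2) If (AC) fails, Theorems~\ref{t:main} and~\ref{t:profile} give a profile at
some $\xi_0$, on some $W$. For $v\in W\cap\Z^d\setminus\{0\}$, $R>|\xi_0|$ and
large $j$,
\[
\tau_{h_j}/T_{h_j}(v,R)\le\max_{0\le s\le1}|P_j(sv)|=O(1),
\]
contrary to the hypothesis.

The assertion about $\kappa_H$ follows, since $\tau_h=h^{-\kappa}$
satisfies (a).\qed

\subsection{Hamiltonians of finite type}

\begin{proof}[Proof of Corollary~\ref{c:type}]
Suppose that $m(\xi,v)\le m$ for $|\xi|\le R$. By compactness,
$\max_{1\le l\le m}|\partial_v^lH(\xi)|\ge c>0$ on this ball. The Taylor
polynomial of degree $m$ of $s\mapsto H(\xi+shv)-H(\xi)$ therefore has supremum
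norm at least $c'h^m$ on $[0,1]$, while the remainder is $O(h^{m+1})$. Hence
\begin{equation}\label{e:Tbound}
T_h(v,R)=O(h^{1-m}).
\end{equation}
If $\xi_0$ is a multiple of an integer vector, then $\xi_0\in h\Z^d$ along a
sequence $h\to0$. If also $m(\xi_0,v)=m$ and $R>|\xi_0|$, then
$T_h(v,R)\ge c\,h^{1-m}$ along that sequence. Part (1) now follows from
Theorem~\ref{t:threshold}.

In (2), the function $m(\cdot,v)$ is finite and upper semicontinuous, hence
bounded on balls. By \eqref{e:Tbound}, (AC) holds for $\tau_h=e^{1/h}$. The
density of an eigenfunction does not depend on time, so the limits in question
belong to $\cM(\tau)$.
\end{proof}

\begin{remark}\label{r:generic}
Let $H$ be smooth, and let $\mathcal Q$ be the space of real polynomials of
degree at most $d+1$. For each $v\ne0$, the map
\[
\R^d\times\mathcal Q\ni(\xi,q)\longmapsto
\big(\partial_v^l(H+q)(\xi)\big)_{1\le l\le d+1}
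\]
is a submersion. Its zero set has dimension $\dim\mathcal Q-1$, and so projects
to a null set in $\mathcal Q$. There are countably many integer vectors $v$.
Thus, for almost every $q$, all orders of contact of $H+q$ are at most $d+1$,
and $H+q$ satisfies (AC) for $\tau_h\gg h^{-d}$.
\end{remark}

\subsection{A Diophantine threshold}

\begin{proof}[Proof of Proposition~\ref{p:dioph}]
First let $(v_2,v_3)\ne0$. If $v_1=0$, then $H$ has degree exactly $4$ on each
line with direction $v$. If $v_1\ne0$, parametrise the line by $s=\xi_1$. Then
$H=s^m+g(s)$, where $g$ has degree exactly $4$. The fifth derivative can vanish
only at $s=0$, and there the fourth does not. In both cases $m(\xi,v)\le5$, so
$T_h(v,R)=O(h^{-4})$ by \eqref{e:Tbound}.

Now let $v=(v_1,0,0)$. Since $m-1$ is even,
$\partial_{\xi_1}H=m\xi_1^{m-1}+(\xi_2-1)^2+(\xi_3-a)^2$ is a sum of
non-negative terms. Integrating it over a segment of length $h|v_1|$ gives,
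for $R$ large,
\[
T_h(v,R)^{-1}\asymp h^{m-1}+h^2\delta(1/h)^2,\qquad
\delta(s):=\dist\big((s,as),\Z^2\big).
\]
If $q$ is an integer nearest to $s$, then $\dist(qa,\Z)\le(1+|a|)\delta(s)$ and
$\delta(q)=\dist(qa,\Z)$. By the definition of the irrationality exponent,
\[
\limsup_{s\to\infty}\frac{\log(1/\delta(s))}{\log s}=\iota(a)-1 .
\]
These directions therefore contribute $\min\{m-1,2\iota(a)\}$ to $\kappa_H$.
This number is at least $4$, so it equals $\kappa_H$.
\end{proof}

\subsection{Two limits of the results}\label{s:limits}

\emph{Absolute continuity does not imply higher integrability.} Let
$H=\xi_1^2-a^2\xi_2^2$ and $\tau_h=1/h$, so that $U_h(t)=e^{-itH(D_x)}$. For
irrational $a$, (AC) holds by Corollary~\ref{c:morse}. If $a$ is not badly
approximable, there are non-zero $v_l\in\Z^2$ with $H(v_l)\to0$. For a
trigonometric polynomial $f$ on $\T$ and $1<p<\infty$,
\[
\big\|e^{-itH(D_x)}[f(v_l\cdot x)]\big\|_{L^{2p}([0,1]\times\T^2)}
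\longrightarrow\|f\|_{L^{2p}(\T)},
\]
while $\|f(v_l\cdot x)\|_{L^2}=\|f\|_{L^2}$. So the propagator is not bounded
from $L^2(\T^2)$ to $L^{2p}([0,1]\times\T^2)$. By the closed graph theorem,
there is a normalised $u\in L^2$ whose density $|e^{-itH(D_x)}u|^2$ is not in
$L^p([0,1]\times\T^2)$. This density belongs to $\cM(1/h)$, as one sees by
taking $u_j=u$.

\medskip
\emph{Tameness cannot be dropped from Theorems~\ref{t:profile}
and~\ref{t:threshold}.} Let $d=1$. Choose a smooth $H$ that vanishes on the
countable compact set $\{l/j^2:j\in\N,\ 0\le l\le j\}$ and is constant on no
interval. The choice $h_j=j^{-2}$, $n_j=0$, $k_i=1$, $\omega_i=0$ is a resonant
cube for every time scale, so (AC) always fails. Yet all the $T_h(v,R)$ are
finite, and the scale $\tau_h=h^{-1}\max_{0<|v|\le1/h}T_h(v,1/h)$ satisfies
$\tau_h\gg T_h(v,R)$ for each $v$ and $R$. At this scale there is no profile at
all.

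\section{Appendix: semiclassical measures and bounded perturbations}

The existence and positivity of the limit \eqref{e:mu}, along a subsequence or
an ultrafilter, follow from the Calder\'on--Vaillancourt and G\aa rding
inequalities; see \cite{Zwo12} or the appendix of \cite{AFM12}. These arguments
use only the boundedness of $U_{h_j}(t)u_j$ in $L^2$, so they need no
regularity of $H$. We write $\widehat\theta(s)=\int\theta(t)e^{-its}dt$.

\begin{lemma}\label{l:basic}
Let all limits be taken along one free ultrafilter.

(1) For $\theta\in C_c^\infty(\R)$, $b\in C_c^\infty(\R^d)$ and $k\in\Z^d$,
\begin{equation}\label{e:fourier}
\int\theta(t)e^{-ik\cdot x}b(\xi)\,d\mu
=\lim_j\sum_nb(h_jn)\,\widehat\theta\big(\Delta_k\lambda_{h_j}(n)\big)\,
\widehat u_j(n+k)\overline{\widehat u_j(n)} .
\end{equation}
In particular the $(t,\xi)$-marginal of $\mu$ is $dt\otimes\bar\mu$, where
$\bar\mu$ is the vague limit of $\sum_n|\widehat u_j(n)|^2\delta_{h_jn}$.

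(2) If $u_j=\sum_{l=1}^Lu_j^l$, where $(u_j^l)_j$ is bounded and has measure
$\mu^l$, then $\mu\le L\sum_l\mu^l$.
\end{lemma}

\begin{proof}
The operator $\Op_h(e^{-ik\cdot x}b)$ sends $e^{i(n+k)\cdot x}$ to
$b(hn+hk/2)e^{in\cdot x}$. Since $b(hn+hk/2)=b(hn)+O(h)$ uniformly in $n$,
integration in $t$ gives (1). For (2), every Hermitian form $q$ satisfies
\[
L\sum_lq(u^l)-q\Big(\sum_lu^l\Big)=\sum_{l<l'}q(u^l-u^{l'}).
\]
Hence $L\sum_l\mu^l-\mu$ is a sum of semiclassical measures, and is positive.
\end{proof}

The last statement applies in particular to the Hamiltonians
$H(hD_x)+h\tau_h^{-1}V_h(t)$, with $V_h(t)$ self-adjoint and uniformly bounded
on $L^2$. Its proof is the argument of \cite{Burq13}.

\begin{proposition}\label{p:pert}
Suppose that $Z(\tau)=\emptyset$. Let
$i\partial_t\psi_h=\lambda_h(D_x)\psi_h+f_h$, with $\psi_h(0)$ bounded in $L^2$
and $f_h$ bounded in $L^1_{\rm loc}(\R;L^2)$. Put
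$\Pi_R=\mathbf 1_{|hD_x|\le R}$, and assume that for every $T$
\[
\lim_{R\to\infty}\limsup_{h\to0}\|(1-\Pi_R)\psi_h\|_{L^2([-T,T]\times\T^d)}=0 .
\]
Then every weak limit $\nu$ of $|\psi_h|^2dt\,dx$ is absolutely continuous.
\end{proposition}

\begin{proof}
Let $E\subset(-T,T)\times\T^d$ be a compact null set, and let $E_\delta$ be its
open $\delta$-neighbourhood. Put
\[
\varepsilon_R(\delta)=\limsup_{h\to0}\ \sup_{\|u\|_{L^2}=1}
\|U_h(t)\Pi_Ru\|_{L^2(E_\delta)} .
\]
Then $\varepsilon_R(\delta)\to0$ as $\delta\to0$. Otherwise a diagonal sequence
would give an element of $\cM(\tau)$ charging $E$, contrary to
Theorem~\ref{t:main}. For small $\delta$, Duhamel's formula and Minkowski's
inequality give
\[
\nu(E)^{1/2}\le C_T\,\varepsilon_R(\delta)
+\limsup_{h\to0}\|(1-\Pi_R)\psi_h\|_{L^2([-T,T]\times\T^d)} .
\]
Letting $\delta\to0$ and then $R\to\infty$, we get $\nu(E)=0$.
\end{proof}

\end{document}
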